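\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title{Volume-preserving Lipschitz structures\\ on topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

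This paper is concerned with the Lipschitz counterpart of the theory of volume forms. Its main object is a \emph{conservative Lipschitz manifold}, by which we mean a topological manifold with an atlas whose changes of charts are locally bi-Lipschitz and preserve the Lebesgue measure. On a closed manifold, such an atlas defines a \emph{good measure}, that is, a finite Borel measure which has no atoms and is positive on non-empty open sets.

Sullivan \cite{Su} proved that, outside dimension $4$, every topological manifold has a Lipschitz atlas and every homeomorphism is a limit of locally bi-Lipschitz ones. The basic problem is whether this remains true in the presence of a measure. Does every good measure come from a conservative Lipschitz atlas? Is every measure-preserving homeomorphism a limit of measure-preserving bi-Lipschitz ones?

For smooth manifolds, the passage from arbitrary maps to volume-preserving ones is provided by Moser's theorem \cite{Mo}, and for piecewise linear manifolds by Kuperberg's version of it \cite{Ku}. In the Lipschitz category this tool is missing. The Jacobian of a bi-Lipschitz map is only a bounded measurable function, and Burago--Kleiner \cite{BK} and McMullen \cite{Mc} have shown that even a positive continuous function need not be such a Jacobian. Both questions nevertheless have a positive answer.

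\begin{main}\label{thmA}
Let $M$ be a closed connected topological manifold of dimension $n\neq4$. Every good measure on $M$ is the measure of a conservative Lipschitz atlas.
\end{main}

\begin{main}\label{thmB}
Let $M$ and $M'$ be closed connected conservative Lipschitz manifolds of dimension $n\neq4$. Every measure-preserving homeomorphism $M\to M'$ is a uniform limit of measure-preserving bi-Lipschitz homeomorphisms.
\end{main}

In particular, the atlas of Theorem~\ref{thmA} is unique up to a measure-preserving homeomorphism arbitrarily close to the identity. Both statements are false in dimension $4$, by the work of Donaldson and Sullivan \cite{DS}.

A related question concerns boundary values: when can a bi-Lipschitz map of a domain be made volume-preserving without being changed on the boundary? We answer it for arbitrary open sets. Write $J_f=|\det Df|$.

\begin{main}\label{thmC}
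Let $\Omega\subsetneq\R^n$ be open, $n\neq4$, and let $f:\Omega\to\R^n$ be $L$-bi-Lipschitz. The following are equivalent.
\begin{enumerate}
\item[(i)] There is an orientation-preserving bi-Lipschitz homeomorphism $\Phi$ of $\R^n$, equal to the identity outside $\Omega$, such that $f\circ\Phi$ preserves volume on $\Omega$.
\item[(ii)] There is a constant $A$ such that, for all $u\in C_c^\infty(\Omega)$,
\[
\Bigl|\int_\Omega u\,(J_f-1)\Bigr|\le A\int_\Omega \dist(x,\partial\Omega)\,|\nabla u| .
\]
\end{enumerate}
If (ii) holds, $\Phi$ can be chosen with a bi-Lipschitz constant depending only on $n$, $L$ and $A$.
\end{main}

For a bounded John domain, and in particular for a bounded Lipschitz domain, (ii) amounts to the equality of the volumes of $\Omega$ and $f(\Omega)$.

Let us mention the closest earlier results. Oh \cite{Oh} and Sikorav \cite{Sik} showed that a volume-preserving homeomorphism of a smooth manifold is a limit of volume-preserving diffeomorphisms as soon as it is a limit of diffeomorphisms. The latter condition always holds for $n\le3$. For $n\ge5$ it holds only in the isotopy classes which contain a diffeomorphism (see M\"uller \cite{Mu}). To our knowledge, Theorem~\ref{thmB} was open for $n\geq 5$, even for smooth manifolds, and Theorem~\ref{thmA} was open for manifolds without a piecewise linear structure. As for boundary values, Dacorogna and Moser \cite{DM} treat regular domains and maps with H\"older continuous derivatives. For bi-Lipschitz data, Prasolov \cite{Pr} recently proved that a bi-Lipschitz embedding of the unit circle which encloses area $\pi$ extends to an area-preserving bi-Lipschitz homeomorphism of the plane. Corollary~\ref{schoenflies} is the version of his theorem in all dimensions other than~$4$.

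The proofs take place in an intermediate class, that of bi-Lipschitz maps whose Jacobian is itself Lipschitz. We call them \emph{regular}. This class is stable under composition and inversion, it contains the smooth maps, and Moser's argument applies to it. We carry out Sullivan's hyperbolic version of the torus trick inside this class. Two of its steps involve an infinite repetition, and each of them leaves the class by creating a Jacobian which oscillates at all scales near a singular set $Z$. The main point is that such a Jacobian can be repaired. It differs from $1$ by the divergence of a vector field of size $\dist(\cdot,Z)$, while its gradient has size $\dist(\cdot,Z)^{-1}$. These two orders compensate exactly, so that Moser's vector field is Lipschitz across $Z$.

We do not know whether Theorem~\ref{thmC} holds in dimension $4$. The restriction on the dimension enters only through the local approximation of embeddings by smooth ones.

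The paper is organized as follows. Section~\ref{defs} fixes the terminology and states the topological results we rely on. Section~\ref{ext} proves an extension theorem for regular embeddings close to the identity; its first subsection contains the geometric construction and its second the repair of the Jacobian. Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in Sections~\ref{exist}, \ref{unique} and~\ref{bdry}. Section~\ref{conseq} draws some consequences, among them the fact that the obstruction to Moser's theorem in the Lipschitz category is purely local.

\section{Definitions and notations}\label{defs}

We assume $n\ge2$, the one-dimensional statements being elementary. Manifolds have no boundary. The open ball of radius $r$ centered at the origin of $\R^m$ is denoted by $B^m(r)$, and $B^m=B^m(1)$.

\subsection{Lipschitz topology}

An \emph{embedding} is an injective continuous map between $n$-manifolds. It is open, by invariance of domain. A locally bi-Lipschitz embedding $f$ between open subsets of $\R^n$ satisfies $|f(E)|=\int_EJ_f$, and $J_{g\circ f}=(J_g\circ f)J_f$ almost everywhere. The sign of $\det Df$ is almost everywhere the local degree of $f$.

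\begin{df}
An embedding $f$ between open subsets of $\R^n$ is \emph{regular} if it is locally bi-Lipschitz and $J_f$ coincides almost everywhere with a locally Lipschitz function. An atlas is \emph{regular} if its changes of charts are.
\end{df}

Regularity is a local property, preserved by composition and inversion. It therefore makes sense for embeddings between manifolds with regular atlases. Smooth embeddings are regular, and so are conservative Lipschitz atlases.

The following elementary facts will be used repeatedly.

\begin{itemize}
\item[(F1)] A continuous map $\R^n\to\R^n$ which is $L$-Lipschitz on a closed set $Z$ and locally $L$-Lipschitz outside $Z$ is $L$-Lipschitz. (Cut a segment at its first and last points in $Z$.)

\item[(F2)] If $f,g:U\to\R^n$ are locally $L$-Lipschitz, then $\det Dg-\det Df=\dv w$ in the sense of distributions, with $|w|\le nL^{n-1}|g-f|$. Indeed $dg_1\wedge\dots\wedge dg_n-df_1\wedge\dots\wedge df_n$ is the differential of
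\[
\sum_i(-1)^{i-1}(g_i-f_i)\,df_1\wedge\dots\wedge df_{i-1}\wedge dg_{i+1}\wedge\dots\wedge dg_n .
\]

\item[(F3)] Let $g$ be an embedding of $V$. If embeddings $g_j$ converge uniformly to $g$ and $C\subset g(V)$ is compact, then $C\subset g_j(V)$ for large $j$ and $g_j^{-1}\to g^{-1}$ uniformly on $C$, by degree theory. If a compact set $A\subset V$ is covered by given open sets, then any map which is injective on each of them and close enough to $g$ is injective on $A$, by the Lebesgue number lemma. A proper embedding into a connected manifold is a homeomorphism.
\end{itemize}

\subsection{Densities with singularities}

Let $Z\subset\R^n$ be closed and non-empty, $U=\R^n\setminus Z$ and $d=\dist(\cdot,Z)$.

\begin{df}
A locally Lipschitz function $\rho$ on $U$ is an \emph{admissible density} if, for some $A$,
\[
A^{-1}\le\rho\le A,\qquad |\nabla\rho|\le A/d .
\]
A bounded measurable function $q$ on $U$ is \emph{balanced} if, for some $A$,
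\[
\Bigl|\int uq\Bigr|\le A\int d\,|\nabla u|\qquad\text{for all }u\in C_c^\infty(U).
\]
\end{df}

By the Hahn--Banach theorem, the last condition is equivalent to $q=\dv w$ for a measurable vector field $w$ on $U$ with $|w|\le Ad$.

The \emph{Whitney cubes} of $U$ are the maximal closed dyadic cubes $Q$ with $\dist(Q,Z)\ge10\diam Q$. They cover $U$. We write $r_Q$ for the side of $Q$ and $tQ$ for the concentric cube of side $tr_Q$. On $5Q$ we have $8\diam Q\le d\le25\diam Q$. Two Whitney cubes are \emph{neighbors} if $5P\cap5Q\ne\emptyset$. In that case $r_P/r_Q\in\{\frac12,1,2\}$, so the number of neighbors of a cube is bounded in terms of $n$. We fix a smooth partition of unity $(\chi_Q)$ on $U$ such that $\chi_Q$ has compact support in $\Int 2Q$ and $|D^j\chi_Q|\le C(n)r_Q^{-j}$ for $j\le2$.

\subsection{Results from geometric topology}

We use the following four theorems.

\begin{itemize}
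\item[(T1)] If $n\ne4$, every embedding of an open $n$-cube into $\R^n$ is a uniform limit of smooth embeddings. For $n\le3$ see \cite{Mun}. For $n\ge5$, all smooth structures on a contractible manifold are concordant, and concordant structures are related by arbitrarily small isotopies \cite[Essays I and IV]{KS}.

\item[(T2)] For every $m\ge1$ there is a closed connected hyperbolic manifold $N=B^m/\Gamma$ such that the complement of a point of $N$ admits a smooth immersion into $\R^m$ \cite{Su}; see also \cite{Ok}. Here $\Gamma$ acts freely on the Poincar\'e ball by M\"obius transformations. For $m=1$, $N$ is a circle.

\item[(T3)] Let $B\subset W\subset\R^n$, with $B$ compact and $W$ open. Every embedding $W\to\R^n$ sufficiently close to the inclusion coincides on $B$ with a homeomorphism of $\R^n$ \cite{EK}.

\item[(T4)] Two good measures of equal total mass on a closed connected manifold are related by a homeomorphism \cite{OU,Fa}.
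\end{itemize}

\section{Extension of regular embeddings}\label{ext}

The purpose of this section is to prove the following version of (T3). It holds in every dimension, including $4$.

\begin{prop}\label{extension}
Let $B\subset W\subset\R^n$, with $B$ compact and $W$ open. For every $\eps>0$ there is $\delta>0$ with the following property. Every regular embedding $h:W\to\R^n$ with $|h-\id|\le\delta$ coincides on $B$ with a regular homeomorphism $H$ of $\R^n$ which has compact support in $W$ and satisfies $|H-\id|\le\eps$.
\end{prop}

It is essential that $\delta$ does not depend on the Lipschitz constants of $h$. Without the condition on Jacobians, the proposition is due to Sullivan \cite{Su}, and a detailed proof is given by Tukia and V\"ais\"al\"a \cite{TV1}.

We first record Moser's argument \cite{Mo} in the form that we need.

\begin{lemma}\label{moser}
Let $\rho_0,\rho_1$ be positive locally Lipschitz functions on an open set $U\subsetneq\R^n$, and let $v$ be a locally Lipschitz vector field on $U$ with $\dv v=\rho_0-\rho_1$. Set $\rho_t=(1-t)\rho_0+t\rho_1$. Suppose that the fields $X_t=v/\rho_t$, extended by zero outside $U$, are $K$-Lipschitz on $\R^n$ for $0\le t\le1$. Then their time-one map $\psi$ is an orientation-preserving $e^K$-bi-Lipschitz homeomorphism of $\R^n$, equal to the identity outside $U$, and $(\rho_1\circ\psi)J_\psi=\rho_0$ almost everywhere on $U$.
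\end{lemma}

\begin{proof}
The flow $\psi_t$ exists and is $e^K$-bi-Lipschitz by Gr\"onwall's inequality. It fixes the complement of $U$, hence preserves $U$. Let $u\in C_c^\infty(U)$. The function $u_t=u\circ\psi_t^{-1}$ is Lipschitz with compact support in $[0,1]\times U$, and $\partial_tu_t+X_t\cdot\nabla u_t=0$ wherever it is differentiable. Hence, for almost every $t$,
\[
\frac d{dt}\int u_t\rho_t=-\int\bigl(v\cdot\nabla u_t+u_t\dv v\bigr)=0 .
\]
Thus $\psi$ carries $\rho_0\,dx$ to $\rho_1\,dx$.
\end{proof}

\begin{lemma}\label{cube}
Let $q$ be a Lipschitz function of integral zero with compact support in an open cube of side $r$. Then $q=\dv v$ for a Lipschitz vector field $v$ with compact support in the same cube and $\Lip v\le C(n)\,r\Lip q$.
\end{lemma}

\begin{proof}
By scaling we may assume that the cube is $(0,1)^n$. Fix $b\in C_c^\infty(0,1)$ of integral one and set
\[
q_i(x)=b(x_1)\cdots b(x_i)\int q(t_1,\dots,t_i,x_{i+1},\dots,x_n)\,dt_1\cdots dt_i .
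\]
Then $q_0=q$, $q_n=0$, and $q_{i-1}-q_i$ has integral zero in the variable $x_i$. Take $v_i=\int_0^{x_i}(q_{i-1}-q_i)\,dx_i$.
\end{proof}

The construction below relies on the next lemma, whose proof is postponed to Section~\ref{repairsec}.

\begin{lemma}[Repair of the Jacobian]\label{repair}
Let $Z\subset\R^n$ be a non-empty closed set of measure zero. Let $\Phi$ be an orientation-preserving bi-Lipschitz homeomorphism of $\R^n$ which fixes the points of $Z$ and whose Jacobian is an admissible density on $\R^n\setminus Z$. For every $\eps>0$ there is a regular homeomorphism $\Phi'$ of $\R^n$ such that $|\Phi'-\Phi|\le\eps$, and $\Phi'=\Phi$ outside the $\eps$-neighborhood of $Z$.
\end{lemma}

\subsection{Extension along a skeleton}

In this subsection all auxiliary sets and smooth maps are chosen before the embedding $h$, which is then assumed sufficiently close to the inclusion. To say that a map constructed from $h$ is \emph{close} to another map means that their uniform distance tends to zero with $\sup|h-\id|$, regardless of Lipschitz constants.

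\subsubsection{Filling a hole}

We begin with a Schoenflies lemma. The wrapping device in its proof is classical; see \cite{Sie}, and \cite{GV} for the Lipschitz Schoenflies theorem.

\begin{lemma}\label{hole}
Let $h$ be a regular embedding of the shell $\mathcal A=\{e^{-20}<|z|<e^{20}\}$ into $\R^n$, sufficiently close to the inclusion. Then $h$ coincides on $\{e^{-1}\le|z|\le e\}$ with a regular homeomorphism of $\R^n$ which is close to the identity on $\{|z|\le e\}$.
\end{lemma}

\begin{proof}
Identify $\R^n\setminus\{0\}$ with $S^{n-1}\times\R$ by means of $\log|z|$, and use the product metric. An interval will stand for its product with $S^{n-1}$. Let $\tau$ be the translation by $10$. Choose a smooth diffeomorphism $c$ supported in $[-15,15]$ and equal to $\tau$ on $[-8,-2]$.

Define $c'=hch^{-1}$ on $h(\mathcal A)$ and $c'=\id$ elsewhere. By (F3), $c'$ is a regular homeomorphism close to $c$ and supported in $[-16,16]$. Hence
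\[
\sigma=c'c^{-1}\tau
\]
is a regular homeomorphism close to $\tau$ and equal to $\tau$ outside $[-26,6]$. For $z\in(-7,-3)$ we have $h(z)\in[-8,-2]$, so $c^{-1}\tau h(z)=h(z)$ and
\[
\sigma h(z)=hc(z)=h\tau(z).
\]
Consequently the formulas
\[
\Phi=\sigma^jh\tau^{-j}\quad\text{on }(10j-7,10j+7),\qquad j\in\Z,
\]
agree on overlaps and define a map with $\Phi\tau=\sigma\Phi$.

An orbit of $\sigma$ meets $[-26,6]$ at most four times, and $\tau$ is an isometry. Therefore $\sigma^j$ is close to $\tau^j$ uniformly in $j$, and $\Phi$ is close to the identity on the whole cylinder. Two points with the same image then lie in a common band $(10j-7,10j+7)$, on which $\Phi$ is injective. So $\Phi$ is injective and proper, and it is an orientation-preserving regular homeomorphism of the cylinder.

Return to $\R^n$ and put $\Phi(0)=0$. Near $0$ and near infinity, $\Phi$ commutes with the homothety of ratio $e^{10}$. It follows that $\Phi$ and $\Phi^{-1}$ have bounded local Lipschitz constants on $\R^n\setminus\{0\}$ and that $|\nabla J_\Phi|\le C/|z|$. By (F1), $\Phi$ is bi-Lipschitz. It remains to apply Lemma~\ref{repair} with $Z=\{0\}$.
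\end{proof}

\subsubsection{The case of a handle}

Write $\R^n=\R^k\times\R^m$, with coordinates $(x,y)$. The geometric scheme of the next proof is Sullivan's.

\begin{lemma}\label{handle}
There are $r,R>0$ with the following property. Let $h:\R^k\times B^m(R)\to\R^n$ be a regular embedding, equal to the identity where $|x|\ge1$ and sufficiently close to the inclusion. Then $h$ coincides on $\R^k\times B^m(r)$ with a regular homeomorphism $H$ of $\R^n$ which is supported in $B^n(R)$ and close to the identity.
\end{lemma}

\begin{proof}
If $m=0$, take $H=h$. Suppose $m\ge1$.

\smallskip
\emph{Wrapping.} Let $\pi:B^m\to N=B^m/\Gamma$ be given by (T2). Let $p\ne\pi(0)$ and let $\alpha:N\setminus\{p\}\to\R^m$ be an immersion. Every germ of a diffeomorphism of $\R^m$ extends to a diffeomorphism of $\R^m$. After composing $\alpha$ with one, we may thus assume that $\alpha\pi=\id$ on $B^m(3r)$, for some $r<\frac16$. Decreasing $r$, we choose a chart $D\cong\R^m$ centered at $p$ and disjoint from $\pi(B^m(3r))$.

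Let $P=\R^k\times N$. Identify $\R^k\times D$ with $\R^n$ in such a way that $\{|x|\le2\}\times\{p\}$ lies in $B^n(e^{-22})$, and let $P_0=P\setminus B^n(e^{-21})$. The set $C=P_0\cap\{|x|\le2\}$ is a compact subset of the domain of the immersion $a=\id\times\alpha$. Take $R$ so large that $a(C)\subset\R^k\times B^m(R)$.

There are $s,s'>0$ such that, for each $z\in C$, the map $a$ embeds the $s$-ball around $z$ onto a set containing the $s'$-ball around $a(z)$. For $z\in C$, let $h_1(z)$ be the point of this $s$-ball which satisfies
\[
a(h_1(z))=h(a(z)).
\]
We have $h_1(z)=z$ where $|x|\ge1$, so $h_1$ extends by the identity to $P_0$. It is close to the inclusion, and it is regular in the interior of $P_0$, being locally the identity or of the form $a^{-1}ha$. It is also injective. Indeed, two points with the same image are near each other, so either both are fixed, or both lie in $C$ and have the same image under $a$.

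Now apply Lemma~\ref{hole} to $h_1$ in the chart $\R^k\times D$, and use the resulting map in place of $h_1$ on the unit ball of this chart. By (F3) we obtain a regular homeomorphism $h_2$ of $P$. It is close to the identity and equal to it where $|x|\ge R_1$, for some $R_1$ independent of $h$.

Let $h_3$ be the lift of $h_2$ to $\R^k\times B^m$ which is close to the identity for the product of the Euclidean and hyperbolic metrics. It is a regular homeomorphism commuting with $\Gamma$. It equals the identity where $|x|\ge R_1$, and it equals $h$ on $\R^k\times B^m(2r)$.

\smallskip
\emph{Compactification.} Let $\lambda(y)=(1-|y|^2)\lambda_0(y)$, where $\lambda_0$ is smooth and positive on the closed unit ball and is chosen so that $\lambda=1$ on $B^m(3r)$. Consider the diffeomorphism $E(x,y)=(\lambda(y)x,y)$ of $\R^k\times B^m$, and set
\[
\Phi=Eh_3E^{-1}\ \text{ on }\R^k\times B^m,\qquad \Phi=\id\ \text{ elsewhere}.
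\]
Then $\Phi=h$ on $\R^k\times B^m(r)$. Let $Z=\{0\}\times S^{m-1}$ and $d=\dist(\cdot,Z)$. The set $T=E(\{|x|\le R_1\}\times B^m)$ has compact closure $T\cup Z$, and $\Phi$ is the identity outside $T$. Hence $\Phi$ is a regular homeomorphism of $\R^n\setminus Z$.

To estimate $\Phi$ near $Z$, let $\gamma\in\Gamma$, $b=\gamma(0)$ and $r_\gamma=1-|b|^2$. There is an orthogonal matrix $O$ such that, with $y'=Oy$,
\[
\frac{\gamma(y)-b}{r_\gamma}=\frac{y'+|y|^2b}{1+2b\cdot y'+|b|^2|y|^2},\qquad
\frac{1-|\gamma(y)|^2}{r_\gamma}=\frac{1-|y|^2}{1+2b\cdot y'+|b|^2|y|^2}.
\]
The right-hand sides depend smoothly on $(b,O,y)$ for $|b|\le1$ and $|y|<1$. For all these values of $b$, including $|b|=1$, the first is a M\"obius embedding of $B^m$ and the second is positive. Therefore the maps
\[
E_\gamma(x,y)=r_\gamma^{-1}\bigl(E(x,\gamma y)-(0,b)\bigr),\qquad\gamma\in\Gamma,
\]
lie in a compact family of smooth embeddings of $\R^k\times B^m$, for the topology of $C^\infty$ convergence on compact sets.

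Let $Y\subset B^m$ be a compact set whose translates under $\Gamma$ cover $B^m$. The sets $T_\gamma=E(\{|x|\le R_1\}\times\gamma Y)$ cover $T$, and on $T_\gamma$ the function $d$ is comparable to $r_\gamma$, uniformly in $\gamma$. Since $h_3$ commutes with $\gamma$, the map $\Phi$ is conjugate to $E_\gamma h_3E_\gamma^{-1}$ by a similarity of ratio $r_\gamma$. Near $T_\gamma$, this formula involves $h_3$ only on a fixed compact neighborhood of $\{|x|\le R_1\}\times Y$, where it is bi-Lipschitz with Lipschitz Jacobian. We conclude that:
\begin{itemize}
\item $\Phi$ and $\Phi^{-1}$ have bounded local Lipschitz constants on $\R^n\setminus Z$;
\item $J_\Phi$ is an admissible density on $\R^n\setminus Z$;
\item $|\Phi^{\pm1}-\id|\le C_0\,\delta\,d$ on $T$, where $\delta$ is the maximal displacement of $h_3$ and $C_0$ does not depend on $h$.
\end{itemize}
The last property shows that $\Phi$ is a homeomorphism of $\R^n$ close to the identity. It has compact support, so it preserves the orientation, and it is bi-Lipschitz by (F1). Lemma~\ref{repair} modifies it, in an arbitrarily small neighborhood of $Z$, into a regular homeomorphism $H$. Finally we increase $R$ so that $B^n(R)$ contains the $1$-neighborhood of $T$.
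\end{proof}

\subsubsection{Induction step}

\begin{proof}[Proof of Proposition~\ref{extension}]
Choose a finite cubical complex which contains $B$ and is contained in $W$, and list its cells by non-decreasing dimension. We treat them one after the other, each time composing $h$ with a regular homeomorphism close to the identity.

Suppose that $h$ is already the identity on an open set $O$, independent of $h$, which contains all the cells preceding the $k$-cell $\sigma$. In particular $\partial\sigma\subset O$. Choose open $k$-cubes $\sigma''\Subset\sigma'\Subset\Int\sigma$ with $\sigma\setminus\sigma''\subset O$. Let $V=\sigma'\times(-t,t)^{m}$, where $m=n-k$. We take $t$ so small that $\overline V$ lies in $W$ and misses the preceding cells, and that $(\sigma'\setminus\sigma'')\times(-t,t)^m\subset O$. Identify the two factors of $V$ smoothly with $\R^k$ and $\R^m$, so that $\sigma\cap V=\R^k\times\{0\}$ and $\sigma''\subset\{|x|<1\}$.

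Read in this chart, $h$ satisfies the hypotheses of Lemma~\ref{handle}. We obtain a regular homeomorphism $H_\sigma$, close to the identity and supported in a fixed compact set $C_\sigma\subset V$. The embedding $H_\sigma^{-1}h$ is regular and close to the inclusion. It is the identity on the union of $O\setminus C_\sigma$ and of the subset $\R^k\times B^m(r)$ of $V$. This union is a fixed open set containing $\sigma$ and the preceding cells, so the induction continues.

After the last cell we have $H^{-1}h=\id$ on $B$, where $H$ is the composition of the $H_\sigma$.
\end{proof}

\subsection{Repair of the Jacobian}\label{repairsec}

We now prove Lemma~\ref{repair}. Let $Z$ be a non-empty closed set, $U=\R^n\setminus Z$ and $d=\dist(\cdot,Z)$. The first step is to replace a measurable solution of the divergence equation by a Lipschitz one. We use a decomposition into pieces of integral zero on Whitney cubes, of the kind found in \cite{DMRT}. Densities which are constant on the tiles of a Whitney-type tiling of the disc were treated by Prasolov \cite{Pr}.

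\begin{lemma}\label{whitney}
Let $\rho$ be an admissible density on $U$ such that $\rho-1$ is balanced. Then $\rho-1=\dv v$ for a locally Lipschitz vector field $v$ on $U$ with
\begin{equation}\label{vbound}
|v|\le Cd,\qquad|Dv|\le C .
\end{equation}
The constant $C$ depends only on $n$ and on the constants in the two hypotheses.
\end{lemma}

\begin{proof}
Write $q=\rho-1=\dv w$ with $|w|\le Cd$. For Whitney cubes $P,Q$ set
\[
F_{QP}=\int(\chi_Q\nabla\chi_P-\chi_P\nabla\chi_Q)\cdot w .
\]
Then $F_{QP}=-F_{PQ}$, $|F_{QP}|\le Cr_Q^n$, and $F_{QP}=0$ unless $2P$ meets $2Q$. Moreover
\[
\sum_PF_{QP}=-\int\nabla\chi_Q\cdot w=\int\chi_Q\,q .
\]
If $2P$ meets $2Q$, then $\Int3P\cap\Int3Q$ contains an open ball of radius $r_Q/4$. Choose a smooth function $\beta_{QP}=\beta_{PQ}$ with compact support in this intersection, of integral one, and with $\Lip\beta_{QP}\le Cr_Q^{-n-1}$. The functions
\[
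q_Q=\chi_Q\,q-\sum_PF_{QP}\,\beta_{QP}
\]
have integral zero, compact support in $\Int3Q$, and Lipschitz constant at most $C/r_Q$. By antisymmetry their sum is $q$. Lemma~\ref{cube} gives fields $v_Q$ supported in $3Q$ with $\dv v_Q=q_Q$ and $\Lip v_Q\le C$, hence $|v_Q|\le Cr_Q$. The cubes $3Q$ have bounded overlap, so $v=\sum v_Q$ satisfies \eqref{vbound}.
\end{proof}

Observe now that if $\rho_0,\rho_1$ are admissible and $v$ satisfies \eqref{vbound}, then
\begin{equation}\label{compensation}
\Bigl|\frac v{\rho_t}\Bigr|\le Cd,\qquad
\Bigl|D\Bigl(\frac v{\rho_t}\Bigr)\Bigr|\le\frac{|Dv|}{\rho_t}+\frac{|v|\,|\nabla\rho_t|}{\rho_t^2}\le C .
\end{equation}
By (F1), the fields $v/\rho_t$, extended by zero on $Z$, are uniformly Lipschitz on $\R^n$, as Lemma~\ref{moser} requires. Taking $\rho_0=\rho$ and $\rho_1=1$, we obtain the following statement, to be used in Section~\ref{bdry}.

\begin{prop}\label{singmoser}
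Under the hypotheses of Lemma~\ref{whitney}, there is an orientation-preserving bi-Lipschitz homeomorphism $\psi$ of $\R^n$, equal to the identity on $Z$, with $J_\psi=\rho$ almost everywhere on $U$. Its bi-Lipschitz constant depends only on $n$ and on the constants in the hypotheses.
\end{prop}

To prove Lemma~\ref{repair} we localize this construction near $Z$ by a logarithmic cut-off.

\begin{proof}[Proof of Lemma~\ref{repair}]
Here constants may depend on $\Phi$. Let $\rho=J_\Phi=\det D\Phi$. Since $\Phi$ is Lipschitz and fixes $Z$, we have $|\Phi-\id|\le Cd$. By (F2), $\rho-1$ is balanced. Let $v$ be given by Lemma~\ref{whitney}.

The smooth function $\tilde d=\sum r_Q\chi_Q$ is comparable to $d$, and satisfies $|\nabla\tilde d|\le C$ and $|D^2\tilde d|\le C/d$. Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $0<\eta<1$ set $\theta=\vartheta(\eta\log\tilde d)$. Then
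\[
|\nabla\theta|\le C\eta/d,\qquad|D^2\theta|\le C/d^2,
\]
with $C$ independent of $\eta$. Consider
\[
\rho'=\rho-\dv(\theta v)=(1-\theta)\rho+\theta-\nabla\theta\cdot v .
\]
The last term is bounded by $C\eta$ and its gradient by $C/d$. So, for small $\eta$, the density $\rho'$ is admissible, with a constant independent of $\eta$. It equals $1$ where $\tilde d<e^{-2/\eta}$, and therefore extends to a locally Lipschitz function on $\R^n$.

The field $\theta v$ satisfies \eqref{vbound}. By \eqref{compensation} and Lemma~\ref{moser}, it yields a bi-Lipschitz homeomorphism $\psi$ with $(\rho'\circ\psi)J_\psi=\rho$. Hence $\Phi'=\Phi\psi^{-1}$ has Jacobian $\rho'$ almost everywhere, and is regular. Finally, $\theta v$ vanishes where $\tilde d\ge e^{-1/\eta}$. Thus $\psi$ is the identity there, and $|\psi-\id|\le Ce^{-1/\eta}$ everywhere. It suffices to take $\eta$ small.
\end{proof}

\section{Existence of conservative atlases}\label{exist}

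From now on $n\ne4$. Proposition~\ref{extension} allows us to glue the local approximations provided by (T1).

\begin{prop}\label{approx}
Let $f:M\to M'$ be an embedding between $n$-manifolds with regular atlases, and let $A\subset M$ be compact. On some neighborhood of $A$, the map $f$ is a uniform limit of regular embeddings.
\end{prop}

\begin{proof}
Call a compact set $B$ \emph{small} if it lies in an open coordinate cube $V$, relatively compact in its chart, such that $f(\overline V)$ lies in a chart of $M'$. Every compact set is a finite union of small ones. It is therefore enough to show that if the conclusion holds for $A$, and $B$ is small, then it holds for $A\cup B$.

Let $f_j\to f$ be regular embeddings on an open set $O\supset A$. By (T1) there are embeddings $g_j\to f$ on $V$ which are smooth in the chosen charts, hence regular. Choose compact neighborhoods $A'\subset O$ of $A$ and $B'\subset V$ of $B$, and an open set $W$ with $A'\cap B'\subset W\Subset O\cap V$.

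By (F3), the regular embeddings $g_j^{-1}f_j$ are defined on $W$ for large $j$ and converge uniformly to the inclusion. Proposition~\ref{extension} provides regular homeomorphisms $H_j\to\id$, compactly supported in $W$, such that $g_jH_j=f_j$ on $A'\cap B'$. The maps equal to $f_j$ on $\Int A'$ and to $g_jH_j$ on $\Int B'$ are thus well defined, and they converge uniformly to $f$. By (F3), for large $j$ they are injective on a fixed compact neighborhood of $A\cup B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We first construct a regular atlas, one chart at a time. Suppose that an open neighborhood $O$ of a compact set $A$ has one. Let $B$ be a compact subset of the domain of a topological chart $\kappa:V\to\R^n$. Choose compact neighborhoods $A'\subset O$ of $A$ and $B'\subset V$ of $B$.

By Proposition~\ref{approx}, near $A'\cap B'$ the map $\kappa$ is a uniform limit of embeddings $\kappa_j$ which are regular for the atlas of $O$. By (T3), for some large $j$ there is a homeomorphism $H$ of $\R^n$ with $H\kappa=\kappa_j$ on $A'\cap B'$. The chart $H\kappa$ on $\Int B'$, together with the given atlas restricted to $\Int A'$, is a regular atlas near $A\cup B$. After finitely many steps we have a regular atlas on $M$.

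Pull back the Lebesgue measure by finitely many of these charts and add the results with the help of a Lipschitz partition of unity. This gives a good measure $\nu$. Because the atlas is regular, the density $\rho$ of $\nu$ in any chart is positive and locally Lipschitz. We normalize $\nu$ to have the same total mass as the given measure $\mu$.

On a small coordinate cube centered at the origin, the map
\[
x\longmapsto\Bigl(\int_0^{x_1}\rho(t,x_2,\dots,x_n)\,dt,\ x_2,\dots,x_n\Bigr)
\]
is bi-Lipschitz with Jacobian $\rho$. Composing the charts with such maps, we obtain a conservative Lipschitz atlas whose measure is $\nu$. We transport it by a homeomorphism carrying $\nu$ to $\mu$, which exists by (T4).
\end{proof}

\section{Uniqueness of conservative atlases}\label{unique}

Proposition~\ref{approx} approximates a measure-preserving homeomorphism by regular ones. Their Jacobians are close to $1$ only in the weak sense, and they may be very large or very small. They can nonetheless be corrected by a small motion. Statements of this type appear in \cite{Fa,Oh,Sik} for homeomorphisms and diffeomorphisms.

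\begin{lemma}\label{small}
Let $M$ be a closed connected conservative Lipschitz manifold with measure $\mu$. Let $\rho_j$ be positive Lipschitz functions such that $\int\rho_j\,d\mu=\mu(M)$ and $\rho_j\mu\to\mu$ weakly. Given $\eps>0$, for large $j$ there is a bi-Lipschitz homeomorphism $\psi_j$ of $M$, $\eps$-close to the identity, which carries $\rho_j\mu$ to $\mu$.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many compact sets, each contained in a chart. In each of these charts, consider the open cubes of side $2r$ centered at points of $r\Z^n$ which meet the corresponding compact set. For small $r$ we obtain a cover $(Q_i)$ of $M$. It splits into $N$ families of pairwise disjoint cubes, where $N$ does not depend on $r$. Fix $r$ so that all $Q_i$ have diameter less than $\eps/N$.

Let $(\chi_i)$ be a Lipschitz partition of unity with $\chi_i$ compactly supported in $Q_i$, and discard the indices for which $\chi_i\equiv0$. Join $i\ne l$ by an edge if $a_{il}=\int\chi_i\chi_l\,d\mu>0$. Since $M$ is connected, so is this graph.

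Write $\rho=\rho_j$. The numbers $m_i=\int\chi_i(\rho-1)\,d\mu$ have sum zero and tend to zero as $j\to\infty$. Using a fixed spanning tree, we can write $m_i=\sum_lF_{il}$, where $F_{il}=-F_{li}$ is defined on the edges and tends to zero as well. The Lipschitz functions
\[
q_i=\chi_i(\rho-1)-\sum_l\frac{F_{il}}{a_{il}}\,\chi_i\chi_l
\]
have compact support in $Q_i$ and integral zero, and their sum is $\rho-1$. For a set $S$ of indices, put
\[
\rho_S=\rho-\sum_{i\in S}q_i=\sum_{i\notin S}\chi_i\,\rho+\sum_{i\in S}\chi_i\Bigl(1+\sum_l\frac{F_{il}}{a_{il}}\,\chi_l\Bigr).
\]
For large $j$ the expressions in parentheses are at least $\frac12$, so all the $\rho_S$ are positive.

If $i\notin S$, Lemmas~\ref{cube} and~\ref{moser} give a bi-Lipschitz homeomorphism supported in $Q_i$ which carries $\rho_S\mu$ to $\rho_{S\cup\{i\}}\mu$. Add the indices one at a time, family after family. The composition $\psi_j$ carries $\rho\mu$ to $\mu$. Each family moves points by less than $\eps/N$, so $\psi_j$ is $\eps$-close to the identity.
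\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $f:(M,\mu)\to(M',\mu')$ be a measure-preserving homeomorphism. By Proposition~\ref{approx} and (F3), it is a uniform limit of regular homeomorphisms $g_j$. We have $g_j^*\mu'=\rho_j\mu$, with $\rho_j$ positive and Lipschitz, and this measure has the same total mass as $\mu$. For every continuous function $u$,
\[
\int u\rho_j\,d\mu=\int u\circ g_j^{-1}\,d\mu'\longrightarrow\int u\circ f^{-1}\,d\mu'=\int u\,d\mu .
\]
Let $\psi_j$ be given by Lemma~\ref{small}. Then $g_j\psi_j^{-1}$ is bi-Lipschitz and carries $\mu$ to $\mu'$. It is as close to $f$ as we wish when $\eps$ is small and $j$ is large.
\end{proof}

\section{Prescribed boundary values}\label{bdry}

In this section $Z=\R^n\setminus\Omega$ and $d=\dist(\cdot,Z)$. In view of Proposition~\ref{singmoser}, the task is to make the Jacobian of $f$ admissible without changing its boundary values.

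\subsection{Regularization on Whitney cubes}

We repeat the gluing of Proposition~\ref{approx} at the scale of each Whitney cube. Uniform bounds come from using only finitely many local models, a device due to Carleson \cite{Ca} and to Tukia and V\"ais\"al\"a \cite{TV2}.

\begin{prop}\label{regularize}
Let $f:\Omega\to\R^n$ be $L$-bi-Lipschitz. There is an orientation-preserving bi-Lipschitz homeomorphism $\varphi$ of $\R^n$ with $|\varphi-\id|\le d/2$ such that $J_{f\circ\varphi}$ is an admissible density on $\Omega$. All constants depend only on $n$ and $L$.
\end{prop}

\begin{proof}
Color the Whitney cubes of $\Omega$ with colors $1,\dots,N$, where $N=N(n)$, so that distinct neighbors have distinct colors. For a real number $s\in[0,N]$, let $Q_s$ be the interior of $(3-s/N)Q$. We shall use constants $\eps_0<\eps_1<\dots<\eps_N=1/(100L)$. They are chosen in decreasing order of the index, each sufficiently small in terms of the next one, of $n$ and of $L$.

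\smallskip
\emph{Local models.} Let $I=[-\frac12,\frac12]^n$. For a Whitney cube $Q$ with center $c_Q$, choose a point $b_Q\in r_Q\Z^n$ nearest to $f(c_Q)$, and set
\[
T_Q(x)=c_Q+r_Qx,\qquad S_Q(x)=b_Q+r_Qx .
\]
We call $S_Q^{-1}gT_Q$ the \emph{normalization at $Q$} of a map $g$. When $P$ and $Q$ are neighbors, the similarities $T_P^{-1}T_Q$ and $S_Q^{-1}S_P$ belong to a finite set depending only on $n$ and $L$. For the second one, note that $(b_P-b_Q)/r_Q$ is a bounded element of $\frac12\Z^n$.

The normalizations of $f$ belong to the compact set of $L$-bi-Lipschitz maps $5I\to\R^n$ whose value at $0$ has norm at most $\sqrt n$. By (T1), there is a finite set of smooth embeddings of $\Int5I$ such that each member of this compact set is $\eps_0$-close to one of them. We thus obtain smooth embeddings $g_Q$ of $\Int5Q$, with $|g_Q-f|\le\eps_0r_Q$, whose normalizations belong to that finite set.

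\smallskip
\emph{Gluing.} By induction on $s$ we construct, for each cube $Q$ of color $s$, a regular embedding $G_Q:Q_s\to\R^n$ such that:
\begin{enumerate}
\item[(a)] $|G_Q-f|\le\eps_sr_Q$;
\item[(b)] $G_Q=G_P$ on $Q_s\cap P_s$ whenever $P$ has color less than $s$;
\item[(c)] the normalization of $G_Q$ at $Q$ belongs to a finite set depending only on $n$ and $L$.
\end{enumerate}
For $s=1$ take $G_Q=g_Q$. Let $Q$ have color $s>1$, and let $P$ range over its neighbors of smaller color. By (b), the maps $G_P$ define a single map $G$ on $\bigcup_PP_{s-1}$, and $|G-f|\le2\eps_{s-1}r_Q$ by (a). Put
\[
W=Q_{s-1/2}\cap\bigcup_PP_{s-1/2},\qquad B=\overline{Q_s}\cap\bigcup_P\overline{P_s}.
\]

The map $G$ is injective on $W$. Indeed, if $G(x)=G(y)$ with $x\in P_{s-1/2}$, then $|x-y|\le4L\eps_{s-1}r_Q$. So $y\in P_{s-1}$, where $G=G_P$ is injective.

For $x\in W$, the map $f$ sends the sphere of radius $r_Q/2$ around $x$ to distance at least $r_Q/(2L)$ from $f(x)$. By degree theory, the image of $g_Q$ contains the open ball of radius $r_Q/(2L)-\eps_0r_Q$ around $f(x)$, hence the point $G(x)$. Therefore $h=g_Q^{-1}G$ is a regular embedding of $W$, and
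\[
|h(x)-x|\le L\,|f(h(x))-f(x)|\le3L\eps_{s-1}r_Q .
\]

There are only finitely many possible pairs $(T_Q^{-1}W,T_Q^{-1}B)$. So if $\eps_{s-1}$ is small enough, Proposition~\ref{extension} applies to $T_Q^{-1}hT_Q$ with $\eps=\eps_s/(2L)$. We obtain a regular homeomorphism $H$, supported in $W$ and equal to $h$ on $B$, with $|H-\id|\le\eps_sr_Q/(2L)$. Then $G_Q=g_QH$ satisfies (a) and (b).

To ensure (c), we select $T_Q^{-1}HT_Q$ once and for all as a function of $s$ and of the triple $(T_Q^{-1}W,T_Q^{-1}B,T_Q^{-1}hT_Q)$. This triple is determined by the normalizations of $g_Q$ and of the $G_P$, together with the similarities $T_P^{-1}T_Q$ and $S_Q^{-1}S_P$. All these data range over finite sets, and (c) follows.

\smallskip
\emph{Conclusion.} Let $G:\Omega\to\R^n$ be equal to $G_Q$ on $Q_N=\Int2Q$ for every $Q$. Each of the finitely many normalizations is bi-Lipschitz with Lipschitz Jacobian on $\frac32I$. Hence $G$ has bounded local bi-Lipschitz constants and $J_G$ is admissible.

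If $G(x)=G(y)$ with $x\in Q$, $y\in P$ and $r_P\le r_Q$, then $|x-y|\le2L\eps_Nr_Q$. So $y\in\Int2Q$ and $x=y$. Moreover, for $x\in Q$, the point $G(x)$ lies in the image under $f$ of the ball of radius $r_Q/2$ around $x$. Thus $\varphi=f^{-1}G$ is an embedding of $\Omega$ into itself with $|\varphi-\id|\le d/2$.

Extend $\varphi$ by the identity on $Z$. It is then continuous, injective and properly homotopic to the identity, hence an orientation-preserving homeomorphism of $\R^n$. By (F1), applied to $\varphi$ and $\varphi^{-1}$, it is bi-Lipschitz.
\end{proof}

\subsection{Correction of the volume}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Condition (ii) says that $J_f-1$ is balanced. Assume this, and let $G=f\varphi$ be given by Proposition~\ref{regularize}. The map $\varphi$ preserves the orientation and each component of $\Omega$. So $\det DG$ and $\det Df$ have the same constant sign on each component. Since $|G-f|\le Ld/2$, (F2) shows that $J_G-J_f$ is balanced. Hence so is $J_G-1$.

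By Proposition~\ref{singmoser}, there is an orientation-preserving bi-Lipschitz homeomorphism $\psi$, equal to the identity on $Z$, with $J_\psi=J_G$ on $\Omega$. Set $\Phi=\varphi\psi^{-1}$. Then $f\Phi=G\psi^{-1}$ has Jacobian $1$, and all constants depend only on $n$, $L$ and $A$.

Conversely, assume (i). From $f=(f\Phi)\Phi^{-1}$ we get $J_f=\det D\Phi^{-1}$ on $\Omega$. Since $\Phi^{-1}$ is Lipschitz and fixes $Z$, we have $|\Phi^{-1}-\id|\le Cd$. By (F2), $J_f-1$ is balanced.
\end{proof}

\section{Some consequences}\label{conseq}

We still assume $n\ne4$. The first consequence is that Moser's theorem holds in the Lipschitz category whenever it holds locally.

\begin{cor}
Let $M$ be a closed connected smooth $n$-manifold with a smooth positive measure $\mu$, and let $\nu$ be a measure of the same total mass. Suppose that, near each point, $\nu$ is the pull-back of the Lebesgue measure by a bi-Lipschitz embedding into $\R^n$. Then $\nu=g^*\mu$ for a bi-Lipschitz homeomorphism $g$ of $M$.
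\end{cor}

\begin{proof}
The local embeddings form a conservative Lipschitz atlas with measure $\nu$. The smooth charts carrying $\mu$ to the Lebesgue measure form one with measure $\mu$. Both define the usual Lipschitz structure of $M$. By (T4) some homeomorphism carries $\nu$ to $\mu$, and by Theorem~\ref{thmB} some bi-Lipschitz homeomorphism does.
\end{proof}

Next we make condition (ii) explicit. A bounded John domain $\Omega$, for instance a bounded domain with Lipschitz boundary, satisfies the improved Poincar\'e inequality \cite{HS,DD}
\begin{equation}\label{poincare}
\inf_{c\in\R}\int_\Omega|u-c|\le C_\Omega\int_\Omega\dist(x,\partial\Omega)\,|\nabla u|,\qquad u\in C_c^\infty(\Omega).
\end{equation}

\begin{cor}\label{john}
Let $\Omega\subset\R^n$ be a bounded John domain and let $f:\overline\Omega\to\R^n$ be a bi-Lipschitz map with $|f(\Omega)|=|\Omega|$. There is a volume-preserving bi-Lipschitz homeomorphism $\Omega\to f(\Omega)$ with the same boundary values as $f$. Moreover, $J_f$ is the Jacobian of a bi-Lipschitz homeomorphism of $\overline\Omega$ which fixes the points of $\partial\Omega$.
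\end{cor}

\begin{proof}
The bounded function $J_f-1$ has integral zero, so $\int u(J_f-1)=\int(u-c)(J_f-1)$ for every $c$. Thus \eqref{poincare} implies (ii). The required maps are $f\Phi$ and $\Phi^{-1}$, with $\Phi$ given by Theorem~\ref{thmC}.
\end{proof}

\begin{cor}[Volume-preserving Schoenflies theorem]\label{schoenflies}
Let $f$ be an $L$-bi-Lipschitz homeomorphism of $\R^n$ with $|f(B^n)|=|B^n|$. The restriction of $f$ to $S^{n-1}$ extends to a volume-preserving $C(n,L)$-bi-Lipschitz homeomorphism of $\R^n$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thmC} to $\Omega=\R^n\setminus S^{n-1}$. Inside the ball, (ii) holds as in Corollary~\ref{john}. Outside, it follows from the boundedness of $J_f-1$ and from the inequality, valid along each ray for compactly supported $u$,
\[
\int_1^\infty|u|\,t^{n-1}dt\le\int_1^\infty|u'|\,\frac{t^n-1}n\,dt\le\int_1^\infty(t-1)\,|u'|\,t^{n-1}dt .\qedhere
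\]
\end{proof}

For $n=2$, every bi-Lipschitz embedding of the circle extends to a bi-Lipschitz homeomorphism of the plane, by a theorem of Tukia \cite{Tu}, and Corollary~\ref{schoenflies} is then Prasolov's theorem \cite{Pr}. In higher dimensions a bi-Lipschitz sphere may be wildly embedded, so the existence of some bi-Lipschitz extension has to be assumed.

\end{document}
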